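\documentclass[hidelinks,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hw}{\mathsf{H}}
\DeclareMathOperator{\sgn}{sgn}

\title{The commuting-operator value of CHSH mod $d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The maximal quantum value of the CHSH mod $d$ Bell function is known for $d=2$ and, since recently, for $d=3$. We determine it for every prime $d$ up to an absolute constant factor: for commuting measurements it is of order $d^{-1/2}$. The previous lower bound was the classical value, which is of order $d^{-2/3}$, so the violation grows like $d^{1/6}$. The strategies come from a trace defined by a sum over planar trivalent graphs. We do not know whether finite-dimensional strategies can do as well. For $d=3$, we also extend the known robust self-test to commuting measurements on arbitrary Hilbert spaces.
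\end{abstract}

\section{Introduction}

In the CHSH mod $d$ game, two players receive independent uniformly random residues $x,y$ modulo a prime $d$. Without communicating, they must answer with residues $a,b$ such that $a+b=xy$. Buhrman and Massar \cite{BM} proposed this game as an extension of the inequality of Clauser, Horne, Shimony and Holt \cite{CHSH}, and it makes sense over any finite field $\F_d$. We write $\beta_c$ for the best classical winning probability. We write $\beta_q$ for the best winning probability with commuting measurements on one Hilbert space. This is the optimization problem studied in \cite{KLM}, and its value is the limit of the NPA hierarchy \cite{NPA}.

The general upper bound is
\begin{equation}\label{eq:upper}
\beta_q\le \frac1d+\frac{d-1}{d\sqrt d},
\end{equation}
proved in \cite{BM} for $d=3$ and by Bavarian and Shor \cite{BS} for all finite fields. It is attained for $d=2$. For $d=3$, Klep, Leijenhorst and Magron \cite{KLM} found an exact sum-of-squares certificate showing that $\beta_q=\frac13+\frac{2\cos(\pi/18)}{3\sqrt3}$. This is the value of a strategy of Ji et al.\ \cite{Ji}, and it is smaller than \eqref{eq:upper}. They deduced a robust self-test for finite-dimensional strategies, and raised the case of larger $d$ as an open direction.

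For larger $d$ even the order of magnitude of $\beta_q$ was unknown. There are numerical strategies for $d\le13$ \cite{LLD}. When $d$ is a square, classical strategies already reach order $d^{-1/2}$ \cite{BS}. For large primes, the best lower bound we are aware of is of order $d^{-2/3}$ and also comes from classical strategies \cite{BS,PP}. The recent Szemer\'edi--Trotter theorem over prime fields \cite{Lewko,MX} shows that classical strategies can do no better. Bavarian and Shor \cite[Problem~1.5]{BS} asked whether, along some infinite family of odd powers of primes, the entangled value is $\Omega(d^{-1/2})$, and whether along some such family it is $O(d^{-1/2-\delta})$.

Our main contribution is to settle the order of $\beta_q$ for all $d$.

\begin{thmA}[Theorem~\ref{thm:value} and Corollary~\ref{cor:violation}]\label{thm:a}
There is an absolute constant $c>0$ such that, for every prime or prime power $d$,
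\[
\frac{c}{\sqrt d}\le\beta_q\le\frac1d+\frac{d-1}{d\sqrt d}.
\]
For prime $d$, the ratio $\beta_q/\beta_c$ is of order $d^{1/6}$.
\end{thmA}

Thus no sum-of-squares certificate, of any degree, improves \eqref{eq:upper} by more than a constant factor. Theorem~\ref{thm:a} answers both questions of Bavarian and Shor for commuting measurements. For finite-dimensional strategies they remain open.

We obtain the strategies from a trace, as in \cite{PSSTW}. The trace is a sum over the non-elliptic webs of Kuperberg \cite{Kup}, and the work lies in proving that it is positive. Several earlier ideas enter. Positive functionals defined by sums over diagrams appear in \cite{BoSp,GJS}. The way we cut webs goes back to \cite{Kup,KK}. Factoring a moment matrix along extremal minimal cuts, and treating the resulting errors recursively, is modelled on the sum-of-squares lower bound for planted clique \cite{BHKKMP}. There positivity holds only up to a limited degree. Here planarity keeps the number of diagrams exponential, and positivity holds in all degrees.

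Our second contribution is a short complement for $d=3$. It removes the finite-dimensionality and tensor-product hypotheses from the self-test of \cite{KLM}.

\begin{thmA}[Theorem~\ref{thm:robust}]\label{thm:b}
Every commuting-operator strategy for CHSH mod $3$ with value at least $\beta_q-\varepsilon$ is, after local isometries, $O(\sqrt\varepsilon)$-close to a direct sum of the four optimal two-qutrit strategies.
\end{thmA}

Theorem~\ref{thm:b} relies on the certificate computed in \cite{KLM}, while Theorem~\ref{thm:a} uses no computation. In Section~\ref{sec:results} we define the trace and derive the results. Section~\ref{sec:discussion} lists what remains open. Section~\ref{sec:methods} proves positivity, and the appendices contain the two remaining proofs.

\section{Results}\label{sec:results}

\subsection{Preliminaries}

\subsubsection{CHSH mod $d$}

Let $\F=\F_d$, and let $\chi$ be a nontrivial additive character of $\F$. A \emph{strategy} consists of a unit vector $\psi$ in a Hilbert space $\mathcal H$ and projection-valued measurements $\{A^x_a\}_{a\in\F}$, $\{B^y_b\}_{b\in\F}$ with $A^x_aB^y_b=B^y_bA^x_a$. Its value is
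\begin{equation}\label{eq:value}
\frac1{d^2}\sum_{a+b=xy}\psi^*A^x_aB^y_b\psi
=\frac1{d^3}\sum_{n,x,y\in\F}\chi(nxy)\,\psi^*X_{x,n}Y_{y,n}\psi,
\end{equation}
where $X_{x,n}=\sum_a\chi(-na)A^x_a$ and $Y_{y,n}=\sum_b\chi(-nb)B^y_b$ are unitary. The supremum of the values is $\beta_q$. For fixed $n$, the sum over $x,y$ has modulus at most $d$ times the norm of the matrix $(\chi(nxy))_{x,y}$. This norm is $\sqrt d$ for $n\ne0$, which proves \eqref{eq:upper}.

For a lower bound it suffices to give positive operators with $\sum_aA^x_a\preceq I$ and $\sum_bB^y_b\preceq I$ that commute as above. Indeed, adding the deficit to one outcome does not lower the value. Then $s\xi=((A^x_a)^{1/2}\xi)_a$ is an isometry $\mathcal H\to\mathcal H^d$, and
$\left(\begin{smallmatrix}0&s^*\\ s&I-ss^*\end{smallmatrix}\right)$
is a unitary on $\C^{d+1}\otimes\mathcal H$ with entries in the first player's algebra. Conjugating the coordinate projections by it gives a projection-valued measurement with upper left entries $A^x_a$ (the first coordinate is assigned to any outcome). We do the same for the second player, with a separate copy of $\C^{d+1}$.

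\subsubsection{Paths and webs}

A \emph{node} is a pair $(i,x)\in\Z_3\times\F$, with \emph{colour} $i$ and \emph{label} $x$. A \emph{path} of length $n\ge0$ is a sequence of $n+1$ nodes in which consecutive colours differ. Let $\mathcal A$ be the $*$-algebra with the paths as a basis. The product $\gamma\gamma'$ is the concatenation if $\gamma$ ends where $\gamma'$ starts, and is zero otherwise. The involution reverses paths. The paths of length zero are orthogonal projections with sum $1$.

A \emph{web} is a graph drawn in a rectangle, considered up to isotopy, with its faces coloured by $\Z_3$ so that the two sides of each edge have different colours. Its vertices lie in the interior and are trivalent. Edges may also end on the top or bottom side, at points called \emph{legs}. An edge is \emph{inner} if both its ends are vertices, and a face is \emph{internal} if it does not touch the boundary of the rectangle. A web is \emph{non-elliptic} if every component has a leg and every internal face has at least six corners. Orienting each edge so that the colour increases by one from right to left identifies these with Kuperberg's non-elliptic $A_2$ webs. There are only finitely many of them with a given number of legs \cite{Kup}.

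A \emph{labelling} assigns an element of $\F$ to each face. Reading the top or bottom side from left to right then gives a path. The two paths have the same first node and the same last node. If an edge ends at a vertex, the face between the other two edges at that vertex is \emph{opposite} to it. An inner edge has two opposite faces, and it is \emph{folded} if they have the same label.

Fix $t>0$ and put $w=td^{-1/4}$. Consider a vertex whose faces of colours $0,1,2$ have labels $x_0,x_1,x_2$. Its weight is
\[
w\,\chi(\pm x_0x_1x_2),
\]
with the plus sign if the colours $0,1,2$ occur in anticlockwise order. For any web $W$, define a matrix indexed by paths by
\[
[W](\gamma',\gamma)=\sum\ \prod_{\text{vertices}}\text{weight},
\]
where the sum is over the labellings with top path $\gamma'$, bottom path $\gamma$ and no folded edge.

\subsection{A trace defined by webs}

Put
\[
K=\sum_{W\text{ non-elliptic}}[W].
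\]
For a closed path $\gamma$ starting at the node $v$, set $\tau(\gamma)=K(\gamma,(v))$. Set $\tau(\gamma)=0$ for all other paths, and extend linearly to $\mathcal A$. Sliding legs around the boundary of the rectangle changes none of the definitions above. Hence
\begin{equation}\label{eq:rotate}
\tau(\gamma\gamma')=\tau(\gamma'\gamma),\qquad K(\gamma',\gamma)=\tau(\gamma'\gamma^*).
\end{equation}

\begin{theorem}\label{thm:positive}
There is an absolute constant $t>0$ such that, for every finite field $\F$, we have $\tau(bb^*)\ge0$ for all $b\in\mathcal A$.
\end{theorem}

The full proof is in Section~\ref{sec:methods}. The idea is as follows.

\begin{proof}[Sketch of the proof]
Cut each web along its lowest and its highest minimal cut. This almost factors $K$, except that edges crossing a cut must not be folded. Removing these conditions by repeated inclusion--exclusion gives an exact factorization $K=L^*GL$. The matrix $L$ is large, but we never need to estimate it. The matrix $G$ is a sum of tensor products of connected pieces, and a piece with $k$ vertices has norm at most $(2^{3/2}t)^k$ for every $d$. For small $t$, induction on the length gives $G\succeq0$.
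\end{proof}

From now on $t$ is this constant. We need only the following values of $\tau$, which are computed in Appendix~\ref{app:moments}.

\begin{lemma}\label{lem:moments}
Every path of length zero has trace $1$. If $u$ has length one and $n\geq1$, then $\tau((u^*u)^n)=\frac1{n+1}\binom{2n}{n}$. Moreover,
\[
\tau\big((1,x),(0,h),(2,y),(1,x)\big)=w\chi(hxy).
\]
\end{lemma}

\subsection{Lower bound on $\beta_q$ for CHSH mod $d$}

\begin{theorem}\label{thm:value}
For every prime power $d$ we have $\beta_q\ge t^2/(16\sqrt d)$.
\end{theorem}

\begin{proof}
Let $\mathcal H$ be the Hilbert space obtained from $\mathcal A$ and the form $\langle b,b'\rangle=\tau(b^*b')$. Let $u$ be a path of length one and $b\in\mathcal A$. By Cauchy--Schwarz, the sequence $m_n=\tau(b^*(u^*u)^nb)$ is log-convex, and
\[
m_n\le\tau\big((u^*u)^{2n}\big)^{1/2}\tau\big((bb^*)^2\big)^{1/2}=O(4^n).
\]
Hence $m_1\le4m_0$, so left multiplication by $u$ has norm at most $2$. Since $\tau$ is a trace, the same holds for right multiplication. Thus $\mathcal A$ acts on $\mathcal H$ from both sides by bounded operators. The two actions commute and respect the involution.

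Write $u_{hx}=((0,h),(1,x))$, $v_{hy}=((0,h),(2,y))$ and $z_{yx}=((2,y),(1,x))$, and put
\[
U_{x,a}=\frac1{\sqrt d}\sum_h\chi(ah)u_{hx},\qquad
V_{y,b}=\frac1{\sqrt d}\sum_h\chi(-bh)v_{hy}.
\]
Let $A^x_a$ be left multiplication by $\frac14U_{x,a}U_{x,a}^*$, and let $B^y_b$ be right multiplication by $\frac14V_{y,b}V_{y,b}^*$. We have $\sum_aU_{x,a}U_{x,a}^*=\sum_hu_{hx}u_{hx}^*$. The terms on the right have norm at most $4$ and orthogonal supports, so $\sum_aA^x_a\preceq I$. Likewise $\sum_bB^y_b\preceq I$. Let $\psi$ be $d^{-1/2}$ times the sum of the $d$ paths of length zero and colour $0$. This is a unit vector.

If $a+b=xy$, then Lemma~\ref{lem:moments} gives
\[
\tau(U_{x,a}^*V_{y,b}z_{yx})=\frac1d\sum_h\chi(-(a+b)h)\,w\chi(hxy)=w.
\]
Since $z_{yx}$ is a unit vector of $\mathcal H$, we get $\|U_{x,a}^*V_{y,b}\|_{\mathcal H}\ge w$. Therefore
\[
\psi^*A^x_aB^y_b\psi=\frac{\tau(U_{x,a}U_{x,a}^*V_{y,b}V_{y,b}^*)}{16d}
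=\frac{\|U_{x,a}^*V_{y,b}\|_{\mathcal H}^2}{16d}\ge\frac{w^2}{16d}.
\]
There are $d^3$ winning tuples $(x,y,a,b)$, so the value is at least $w^2/16$.
\end{proof}

\begin{corollary}\label{cor:violation}
For prime $d$ we have $\beta_q/\beta_c=\Theta(d^{1/6})$.
\end{corollary}

\begin{proof}
As observed in \cite{BS}, a deterministic strategy gives $d$ points $(x,a(x))$ and $d$ lines $\{(x,a):a=xy-b(y)\}$, and it wins exactly on the incident pairs. By \cite[Theorem~1]{Lewko}, $m$ points and $n$ lines in $\F_d^2$ with $mn\le d^3$ have at most $3(mn)^{2/3}+m+n$ incidences. So $\beta_c\le5d^{-2/3}$. Also $\beta_c=\Omega(d^{-2/3})$ by \cite{BS,PP}. Now use Theorem~\ref{thm:value} and \eqref{eq:upper}.
\end{proof}

The game can also be played over the ring $\Z/d\Z$ for composite $d$.

\begin{corollary}
Over $\Z/d\Z$ we have $\beta_q=d^{-1/2+o(1)}$ as $d\to\infty$ through all integers.
\end{corollary}

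\begin{proof}
The matrix $(e^{2\pi\mathrm inxy/d})_{x,y}$ has norm $\sqrt{d\gcd(n,d)}$. So \eqref{eq:value} gives $\beta_q\le d^{-1/2}\sum_{g\mid d}g^{-1/2}=d^{-1/2+o(1)}$.

For the lower bound, write $d=r^2s$, where $s$ is a product of $\nu$ distinct primes. By the Chinese remainder theorem, a tensor product of the strategies above wins the game modulo $s$ with probability at least $(t^2/16)^\nu s^{-1/2}$, and $\nu=o(\log d)$. Write $x=x_0+rx_1$ and $y=y_0+ry_1$ with $0\le x_0,y_0<r$. The players play modulo $s$ on $x_1,y_1$ and obtain $a',b'$. They answer $x_0^2+rx_0x_1+r^2a'$ and $ry_0y_1+r^2b'$. This wins whenever they win modulo $s$ and $x_0=y_0$. The latter event is independent of the former and has probability $1/r$.
\end{proof}

\subsection{Robust self-testing for $d=3$ with commuting measurements}\label{sec:robust}

Let $\Lambda=\Z_3*\Z_3*\Z_3$. A strategy for $d=3$ is a unitary representation of $\Lambda\times\Lambda$, with generators $X_x=X_{x,1}$ and $Y_y=Y_{y,1}$, together with a unit vector $\psi$. Its value is $\psi^*p_3\psi$, where $p_3\in\C[\Lambda\times\Lambda]$ is given by \eqref{eq:value}. The proofs of \cite[Theorems~1 and~4]{KLM} provide finitely many $g_j\in\C[\Lambda\times\Lambda]$ and a quotient $\Gamma$ of $\Lambda$, of order $81$, with the following properties.
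\begin{enumerate}[(F1)]
\item $\beta_q-p_3=\sum_jg_j^*g_j$.
\item If $r\in\Lambda\times\Lambda$ is trivial in $\Gamma\times\Gamma$, then $r-1$ lies in the left ideal generated by the $g_j$.
\item The element $p_3$ has the eigenvalue $\beta_q$ in exactly four irreducible representations $\pi_1,\dots,\pi_4$ of $\Gamma\times\Gamma$. Each acts on $\C^3\otimes\C^3$, and the eigenspace is spanned by a maximally entangled state $\psi_i$.
\end{enumerate}
Fix a section $s:\Gamma\to\Lambda$, and use it in both coordinates. For a strategy on $\mathcal H$, define the isometry
\[
U:\mathcal H\to\ell^2(\Gamma\times\Gamma)\otimes\mathcal H,\qquad
U\xi=\frac1{|\Gamma|}\sum_{g\in\Gamma\times\Gamma}\delta_g\otimes s(g)\xi.
\]
It is local: it is the product of two isometries, each with entries in the algebra of one player. Let $\rho$ be the right regular representation of $\Gamma\times\Gamma$, tensored with the identity on $\mathcal H$.

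\begin{theorem}\label{thm:robust}
There is an absolute constant $C_1$ with the following property. For every strategy with value at least $\beta_q-\varepsilon$, on any Hilbert space, there is a unit vector $\phi=\bigoplus_{i=1}^4\psi_i\otimes\phi_i$ in the sum of the $\pi_i$-isotypic components of $\rho$ such that
\[
\|Ur\psi-\rho(r)\phi\|\le C_1\sqrt\varepsilon\qquad\text{for all }r\in\{1,X_x,Y_y\}.
\]
\end{theorem}

The proof is in Appendix~\ref{app:robust}. The isometry $U$ is the averaging map behind the Gowers--Hatami theorem \cite{GH}. See \cite{Zhao} for a general operator-algebraic treatment of robust self-testing.

\section{Discussion}\label{sec:discussion}

Two stronger statements are not proved here.

The first concerns the constant. We have not optimized $c$, and the proof makes it very small, so Theorem~\ref{thm:a} gives no new numerical information for small $d$. One would like to know whether $\sqrt d\,\beta_q\to1$ along the primes. The basic two-vertex web has norm $t^2$ (see Lemma~\ref{lem:norm}), which points to $t=1$ as the natural threshold. Our proof adds up norms of individual diagrams and does not reach it.

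The second concerns the dimension. We do not know whether $\tau$ can be approximated by traces on matrix algebras. If it can, Theorem~\ref{thm:a} also holds for finite-dimensional strategies. If instead the finite-dimensional value is $o(d^{-1/2})$ along some sequence of primes, then CHSH mod $d$ separates the two models by an unbounded factor.

\section{Methods}\label{sec:methods}

This section proves Theorem~\ref{thm:positive}. By \eqref{eq:rotate}, we have to show that $\langle f,Kf\rangle\ge0$ for every finitely supported function $f$ on paths.

\subsection{Cutting a web}

Write $V\circ U$ for the web $V$ stacked on top of the web $U$. If $V\circ U$ is non-elliptic, so are $U$ and $V$. Write $W^*$ for the reflection of $W$ in a horizontal line, so that $[W^*]=[W]^*$. An \emph{identity} is a web that consists of vertical edges.

Along the boundary of a face, the neighbouring faces alternate between the other two colours. In particular, internal faces have an even number of corners. For a connected web with legs, Euler's formula reads
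\begin{equation}\label{eq:euler}
\sum_{\text{internal faces}}(6-\#\text{corners})+\sum_{\text{other faces}}(3-\#\text{corners})=6.
\end{equation}
A connected web with $k$ vertices has at most $k+2$ legs.

A \emph{gap} is the segment of the top or bottom side between two consecutive legs. Start at one of these legs and follow the boundary of the face of the gap into the web. If we first return to the boundary of the rectangle at the other leg, the \emph{angle} of the gap is the number of corners passed. Otherwise the angle is infinite.

Suppose that a top gap of $W$ has angle $0$, $1$ or $2$. Then $W=E\circ W'$, where $E$ consists of vertical edges and, respectively, one \emph{cup} $\cup$, one \emph{fork} $\mathsf Y$, or one $\Hw$ (two vertical edges joined by a rung). The web $W'$ is determined by $W$ and the gap. The reflections of a cup and a fork are a \emph{cap} and a \emph{merge}. We call the webs $E$ and $E^*$ \emph{elementary}. A web is
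\begin{itemize}
\item \emph{expanding} if it is a composite of zero or more cups, forks and $\Hw$'s;
\item \emph{contracting} if its reflection is expanding;
\item \emph{flat} if it is a non-elliptic composite of zero or more $\Hw$'s;
\item \emph{rigid} if it is non-elliptic and all its top gaps have angle at least $3$.
\end{itemize}
In an expanding web, the bottom legs are joined to the top by pairwise disjoint curves inside the graph. We call these \emph{routes}. In particular, no edge joins two bottom legs, and no vertex is attached to two bottom legs. In a contracting web there are routes from all top legs to the bottom.

\begin{lemma}\label{lem:rigid}
Let $R$ be rigid, and let $Z$ be a web that can be stacked on $R$.
\begin{enumerate}[(i)]
\item Every component of $R$ has a bottom leg.
\item $R$ is contracting. Unless it is an identity, it has fewer top legs than bottom legs.
\item For $j\le2$, a top gap has angle $j$ in $Z\circ R$ if and only if it has angle $j$ in $Z$.
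\item Suppose that $Z$ is non-elliptic and has no bottom gap of angle $0$. Then $Z\circ R$ is non-elliptic if and only if no gap between them has angle $1$ in $Z$ and angle $3$ in $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If some component has only top legs, then there is such a component whose legs are consecutive. All but one of its non-internal faces belong to top gaps of $R$. So the left side of \eqref{eq:euler} is at most $3$, a contradiction.

(ii) Remove caps, merges and $\Hw$'s from the bottom for as long as possible. In the remaining web, all gaps on both sides have angle at least $3$. By (i) and its reflection, each component has legs on both sides, so the components lie side by side. Apply \eqref{eq:euler} to one component. Only its leftmost and rightmost faces can contribute positively, so neither has a corner, and the component is a vertical edge. Thus $R$ is contracting. If no cap or merge was removed, then $R$ is a composite of $\Hw$'s, which is rigid only if it is an identity.

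(iii) By (i), a face boundary that enters $R$ at a top leg either ends on the bottom, or returns at the other leg of the same gap. In the second case it passes at least three corners of $R$.

(iv) By (i), every component of $Z\circ R$ has a leg, and a face of $R$ meets the top of $R$ in at most one segment. So a new internal face consists of one face of $Z$ and $r\ge1$ faces of $R$, each of the latter with at least three corners. If $r\ge2$, it has at least six corners. If $r=1$, its number of corners is the sum of the two angles of a gap. This sum is even, so it is less than six only for the angles $1$ and $3$.
\end{proof}

\begin{lemma}\label{lem:cut}
Every non-elliptic web is $Q\circ R$ for a unique expanding $Q$ and a unique rigid $R$. Moreover, $(R',M,R)\mapsto R'^*\circ M\circ R$ is a bijection from the composable triples with $R,R'$ rigid and $M$ flat to the non-elliptic webs.
\end{lemma}

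\begin{proof}
For existence, remove cups, forks and $\Hw$'s from the top for as long as possible. Suppose that $Q\circ R=Q_1\circ R_1$ are two such decompositions, and remove the elementary factors of $Q_1$ one at a time. By Lemma~\ref{lem:rigid}(iii), each is removed from the part above $R$. Hence $Q=Q_1\circ P$ and $R_1=P\circ R$, and $P$ is rigid. The routes of $Q$ show that $P$ has at least as many top legs as bottom legs. By Lemma~\ref{lem:rigid}(ii), $P$ is an identity.

Now apply the first statement to $Q^*$. This gives $Q=R'^*\circ M$ with $R'$ rigid and $M$ contracting. The routes of $Q$ show that $M$ has no cap or merge, so $M$ is flat. Conversely, take any triple as in the statement. Then $M^*\circ R'$ is non-elliptic by Lemma~\ref{lem:rigid}(iv), and its reflection $Q=R'^*\circ M$ is expanding by (ii). So $Q\circ R$ is non-elliptic by (iv). It determines the triple by the first statement.
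\end{proof}

\subsection{Removing the conditions along a cut}

An edge that crosses a cut may be inner in the whole web, and is then required not to be folded. We keep track of this with marks.

An edge from a leg to a vertex may be \emph{marked}. The leg then displays one more element of $\F$, namely the label of the opposite face. In a flat web we also allow a mark on an edge that runs from bottom to top. Its two legs then display the same, arbitrary, element of $\F$. The \emph{type} $\sigma$ of a side is its sequence of colours together with its set of marked legs. Let $H_\sigma$ be the $\ell^2$ space on the possible face labels and displayed elements. For a marked web $W$ with bottom type $\sigma$ and top type $\sigma'$, the definition of $[W]$ now gives an operator $H_\sigma\to H_{\sigma'}$.

Suppose that no edge of $U$ has both ends on top, and no edge of $V$ has both ends on the bottom. Write the condition on each new inner edge of $V\circ U$ as $1-\mathbf 1[\text{folded}]$ and expand. This gives
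\begin{equation}\label{eq:glue}
[V\circ U]=\sum_S(-1)^{|S|}[V_S][U_S].
\end{equation}
Here $S$ runs over the sets of middle legs that are attached to a vertex on both sides, and the subscript means that these legs are marked.

Fix $f$. For each type $\sigma$ put
\[
a_\sigma=\sum_R[R]f\in H_\sigma,
\]
where $R$ runs over the rigid webs with top type $\sigma$ and no marks on the bottom. In particular, each marked leg of $R$ is attached to a vertex. By Lemma~\ref{lem:rigid}(ii), $a_\sigma=0$ if $\sigma$ is longer than every path in the support of $f$. Lemma~\ref{lem:cut} and the expansion used for \eqref{eq:glue} give
\begin{equation}\label{eq:first}
\langle f,Kf\rangle=\sum_M\sgn(M)\langle a_{\sigma'},[M]a_\sigma\rangle.
\end{equation}
The sum is over marked flat webs $M$, with bottom type $\sigma$ and top type $\sigma'$, and $\sgn(M)$ is $-1$ to the number of marked edges.

We now express $a_\sigma$, for a marked type $\sigma$, through longer types. For a set $S$ of top legs, let $Y_S$ be the web with a merge below each leg of $S$ and vertical edges elsewhere. A \emph{trapezoid} is a chain of three vertices, each attached to one bottom leg, with the outer two also attached to one top leg each. Its top gap has angle $3$. For a set $B$ of gaps, no two of which share a leg, let $T_B$ be the web with a trapezoid below each gap of $B$ and vertical edges elsewhere.

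Let $\sigma$ have the set of marks $S$. A \emph{layer} $Z$ below $\sigma$ consists of the following data:
\begin{enumerate}[(1)]
\item a rigid web $Z_1=Y_S\circ Q_1$ with top type $\sigma$, where $Q_1$ is expanding;
\item a set $B$ of bottom gaps of $Z_1$ that have angle $1$;
\item a rigid web $Z_2=T_B\circ Q_2$, where $Q_2$ is expanding;
\item a set $S'$ of marked bottom legs of $Z_1\circ Z_2$, each attached to a vertex.
\end{enumerate}
We write $[Z]$ for the operator of the marked web $Z_1\circ Z_2$, which need not be non-elliptic. We write $\sigma(Z)$ for its bottom type, and put $\sgn(Z)=(-1)^{|B|+|S'|}$.

The routes of $Q_1$ and $Q_2$ have two consequences. First, a vertex of $Z_1$ that is attached to two bottom legs must be a merge of $Y_S$. So no two gaps in $B$ share a leg, and $T_B$ is defined. In $Z_2$ there is no such vertex. Second, every bottom leg of $Z_1$ or $Z_2$ is connected to the top. Together with Lemma~\ref{lem:rigid}(i), this shows that
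\begin{equation}\label{eq:through}
\text{every component of $Z_1$ and of $Z_2$ has legs on both sides.}
\end{equation}
By Lemma~\ref{lem:rigid}(ii), the only layer with $S=\emptyset$ is the identity. If $S\ne\emptyset$, then $\sigma(Z)$ is strictly longer than $\sigma$.

\begin{lemma}\label{lem:recursion}
We have $a_\sigma=\sum_Z\sgn(Z)[Z]a_{\sigma(Z)}$, where $Z$ runs over the layers below $\sigma$.
\end{lemma}

\begin{proof}
A rigid web has disjoint routes from its top legs, so different top legs are never attached to the same vertex. The webs in the definition of $a_\sigma$ are therefore the rigid webs of the form $Y_S\circ U$. Decompose $U=Q_1\circ R$ by Lemma~\ref{lem:cut}. By Lemma~\ref{lem:rigid}(iii) and (iv), these webs correspond bijectively to the pairs $(Z_1,R)$ such that $Z_1$ is as in (1), $R$ is rigid, and no gap has angle $1$ in $Z_1$ and angle $3$ in $R$. Inclusion--exclusion over the last condition gives
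\[
a_\sigma=\sum_{Z_1,B}(-1)^{|B|}\sum_R[Z_1\circ R]f,
\]
where $R$ runs over the rigid webs with angle $3$ at every gap of $B$.

In such a web $R$, each gap of $B$ is bounded by a trapezoid. We check that these trapezoids share no vertex. Their outer vertices are distinct because they are attached to different top legs. A middle vertex is not attached to a top leg, since the route from that leg would run into an outer vertex. A common middle vertex would have four neighbours.

So $R$ runs over the rigid webs of the form $T_B\circ U$. Use Lemma~\ref{lem:cut} and Lemma~\ref{lem:rigid}(iii), (iv) again. These webs are, uniquely, the composites $Z_2\circ R'$ with $Z_2$ as in (3) and $R'$ rigid. This time there is no further condition, because $Z_2$ has no bottom gap of angle $0$ or $1$. Finally, apply \eqref{eq:glue} to $(Z_1\circ Z_2)\circ R'$, as \eqref{eq:through} allows, and sum over $R'$.
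\end{proof}

\subsection{Norm estimates}

The next lemma is the only part of this section that uses the arithmetic of $\F$.

\begin{lemma}\label{lem:norm}
If $W$ is a marked flat web or a layer, with $k$ vertices, then $\|[W]\|\le(2^{3/2}t)^k$.
\end{lemma}

\begin{proof}
We start with the elementary webs. A cap sums over one label, so caps and cups have norm $d^{1/2}$. A merge does the same with coefficients of modulus $w$, so merges and forks have norm $w\sqrt d=td^{1/4}$. A merge whose top leg is marked displays this label instead of summing over it, so it has norm $w=td^{-1/4}$.

For an $\Hw$, let $x,x'$ be the labels on the left and right, and let $y,y'$ be the labels below and above the rung. The left and right faces are opposite to the rung, so $x\ne x'$. The two vertices have opposite orientations. Hence for fixed $x,x'$ we get the matrix
\[
\big(w^2\chi(\pm yy'(x-x'))\big)_{y',y},
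\]
whose norm is $w^2\sqrt d=t^2$.

Now suppose that $W$ is written as a composite of elementary webs. Then $[W]$ differs from the product of their operators in two ways.

First, the other inner edges must not be folded either. There are at most $3k/2$ of them. If $x,x'$ are the labels of the faces opposite to such an edge, we write
\[
\mathbf 1[x\ne x']=1-\frac1d\sum_{n\in\F}\chi(nx)\chi(-nx').
\]
Every face meets some horizontal level between the elementary factors, or the top or bottom side. Multiplication by a character of its label is a unitary at that level. So each of these conditions costs a factor of at most $2$.

Second, there are marks. The element displayed at a marked bottom leg is carried along as a tensor factor $\C^d$, up to a level that meets the opposite face. There we apply the map $\delta_z\otimes\delta_x\mapsto\mathbf 1[z=x]\delta_x$, which has norm $1$. Marked top legs of a flat web are treated with the adjoint map, and marked vertical edges with the identity.

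Thus $\|[W]\|$ is at most $2^{3k/2}$ times the product of the elementary norms. This proves the lemma for flat webs.

For a layer, we use the marked merges of $Y_S$, a factorization of $Q_1$ as an expanding web, and a factorization of $Z_2$ as a contracting web. Let $n_0$ and $n_1$ be the numbers of top and bottom legs of $Z_1$, and let $n_2$ be the number of bottom legs of $Z_2$. The product of the elementary norms is $t^kd^{e/4}$, where
\[
e=-|S|+(n_0+|S|-n_1)+(n_2-n_1)=(n_0-n_1)+(n_2-n_1).
\]
The $n_0$ routes of the contracting web $Z_1$ use at most one of the two legs of each gap in $B$, since both are attached to the same vertex. So $n_0\le n_1-|B|$. The web $T_B$ has $n_1+|B|$ bottom legs and $Q_2$ is expanding, so $n_2\le n_1+|B|$. Hence $e\le0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:positive}}

Substitute Lemma~\ref{lem:recursion} repeatedly into both sides of the inner product in \eqref{eq:first}. A marked type becomes longer at each step, so after finitely many steps only unmarked types contribute.

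The resulting terms are indexed by \emph{towers}. A tower $\Theta$ consists of a marked flat web, a chain of layers below it, and a reflected chain of layers above it. Each chain continues until no marks are left, and we regard it as padded with identity layers after that. Let $[\Theta]$ be the product of the operators and $\sgn(\Theta)$ the product of the signs. The vectors $a_\sigma$ with $\sigma$ unmarked form a finitely supported function $a$ on paths, and
\[
\langle f,Kf\rangle=\langle a,Ga\rangle,\qquad G=\sum_\Theta\sgn(\Theta)[\Theta].
\]
Each entry of $G$ is a finite sum, and reflection shows that $G$ is Hermitian. It remains to prove that $G\succeq0$.

By \eqref{eq:through}, every component of the stacked web of a tower runs from its bottom to its top. So the components lie side by side, and a gap between two of them has infinite angle in every constituent web. The conditions that define a tower therefore hold if and only if they hold for each component. Thus every tower is, in a unique way, a row of connected towers, and every such row with matching colours is a tower. Signs and matrix entries are multiplicative along the row.

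\begin{lemma}\label{lem:count}
There is an absolute constant $C$ such that at most $C^k$ connected towers have $k\ge1$ vertices. A connected tower without vertices is a single unmarked vertical edge.
\end{lemma}

\begin{proof}
Every mark forces a vertex in the next layer, which gives the second statement. A component of a layer is itself a layer, so it is an unmarked vertical edge unless it has a marked top leg. List the components with a marked top leg, layer by layer and from left to right, for each of the two chains. These lists and the flat web determine the tower: the marks show where each component is attached and when a layer is complete.

There are at most $12^m$ rooted planar maps with $m$ edges \cite{Tutte}. A connected web with $j\ge1$ vertices has at most $2j+1$ edges. The colours, the division of the legs into top and bottom, the marks, the set $B$, and the division of the vertices between $Z_1$ and $Z_2$ take $O(j)$ bits. So there are $2^{O(j)}$ possible components with $j$ vertices. The flat web has at most $k+2$ components, because it has no more bottom legs than the tower. The lists have at most $k$ entries. Multiplying these counts gives $2^{O(k)}$.
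\end{proof}

Let $A$ be a matrix from paths of length $n$ to paths of length $m$ that preserves the end nodes. Define $A\otimes G$ by
\[
(A\otimes G)(\gamma_1'\gamma_2',\gamma_1\gamma_2)=A(\gamma_1',\gamma_1)\,G(\gamma_2',\gamma_2),
\]
where $\gamma_1'$ and $\gamma_1$ have lengths $m$ and $n$, and let all other entries be zero. Let $I_j$ be the identity on paths of length $j$, and put $D_j=I_j\otimes G$. Splitting off the leftmost component of a tower gives
\begin{equation}\label{eq:G}
G=I_0+D_1+\sum_\Theta\sgn(\Theta)\,[\Theta]\otimes G,
\end{equation}
where $\Theta$ now runs over the connected towers with at least one vertex.

Take $t=1/(12C)$. We show by induction on $N$ that
\[
G\succeq\tfrac12D_1\succeq0\quad\text{on functions supported on paths of length at most }N.
\]
For $N=0$ we have $G=I_0$ and $D_1=0$. Let $N\ge1$. On paths of length at most $N$, the matrices $D_j$ with $j\ge1$ and $[\Theta]\otimes G$ involve $G$ only on lengths at most $N-1$. So the induction hypothesis gives $0\preceq D_{j+1}\preceq2D_j$ for $j\ge1$.

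Let $\Theta$ be connected, with $k\ge1$ vertices, $m\ge1$ top legs and $n\ge1$ bottom legs. Then $m+n\le k+2$, and $\|[\Theta]\|\le(2^{3/2}t)^k$ by Lemma~\ref{lem:norm}. Since $G$ is positive semidefinite on the second factor, Cauchy--Schwarz gives
\begin{align*}
|\langle\xi,([\Theta]\otimes G)\xi\rangle|
&\le\|[\Theta]\|\,\langle\xi,D_m\xi\rangle^{1/2}\langle\xi,D_n\xi\rangle^{1/2}\\
&\le(2^{3/2}t)^k\,2^{(m+n-2)/2}\langle\xi,D_1\xi\rangle
\le(4t)^k\langle\xi,D_1\xi\rangle.
\end{align*}
By \eqref{eq:G} and Lemma~\ref{lem:count},
\[
G\succeq\Big(1-\sum_{k\ge1}(4Ct)^k\Big)D_1=\tfrac12D_1.
\]
This completes the induction and the proof of Theorem~\ref{thm:positive}.\qed

\appendix

\section{Proof of Lemma~\ref{lem:moments}}\label{app:moments}

A non-elliptic web without legs is empty, so paths of length zero have trace $1$.

The path $(u^*u)^n$ alternates between two nodes. A web that contributes to its trace has no bottom legs, so by Lemma~\ref{lem:rigid}(i) it has a top gap of angle at most $2$. The two faces next to this gap have the same colour and the same label. Equality of the colours excludes angle $1$. Equality of the labels excludes angle $2$, since the rung would be folded. So the web has a cup, and removing it leaves the same problem for $n-1$. Hence the contributing webs are exactly the non-crossing matchings of $2n$ points, and each contributes $1$.

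By \eqref{eq:euler}, every component of a non-elliptic web has at least two legs. So a web that contributes to the trace of the triangle is connected. Its three non-internal faces have different colours, so each has an odd number of corners. By \eqref{eq:euler}, each has exactly one, and the web is a single vertex. The colours $1,0,2$ occur clockwise around it, so its weight is $w\chi(hxy)$.\qed

\section{Proof of Theorem~\ref{thm:robust}}\label{app:robust}

All implied constants depend only on the $g_j$, on the section $s$, and on the group algebra element under consideration. By (F1), $\|g_j\psi\|\le\sqrt\varepsilon$ for all $j$. By (F2), $\|(r-1)\psi\|=O(\sqrt\varepsilon)$ for each fixed $r$ that is trivial in $\Gamma\times\Gamma$.

For $r\in\Lambda\times\Lambda$ with image $\bar r$ in $\Gamma\times\Gamma$, we have
\[
Ur\psi-\rho(r)U\psi=\frac1{|\Gamma|}\sum_g\delta_g\otimes s(g\bar r)\big(s(g\bar r)^{-1}s(g)r-1\big)\psi.
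\]
Each element $s(g\bar r)^{-1}s(g)r$ is trivial in $\Gamma\times\Gamma$. By linearity,
\begin{equation}\label{eq:intertwine}
\|Ub\psi-\rho(b)U\psi\|=O(\sqrt\varepsilon)\qquad\text{for each fixed }b\in\C[\Lambda\times\Lambda].
\end{equation}
Taking $b=g_j$ gives $\|\rho(g_j)U\psi\|=O(\sqrt\varepsilon)$. Hence by (F1),
\[
\langle U\psi,(\beta_q-\rho(p_3))U\psi\rangle=O(\varepsilon).
\]
The operator $\beta_q-\rho(p_3)$ is a fixed positive semidefinite matrix tensored with the identity, so its spectral gap does not depend on the strategy. Therefore $U\psi$ is within $O(\sqrt\varepsilon)$ of a unit vector $\phi$ in its kernel. By (F3), $\phi$ has the stated form. Now apply \eqref{eq:intertwine} with $b\in\{1,X_x,Y_y\}$.\qed

\end{document}
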